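# $p$-adic Hodge parameters and invariant norms for $\mathrm{GL}_n(K)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any finite extension of $\mathbb Q_p$. Let $r$ be an absolutely irreducible $n$-dimensional representation of $\mathrm{Gal}_K$ that comes from an automorphic form on a definite unitary group. We show that $r$ is determined by the associated locally algebraic representation of $\mathrm{GL}_n(K)$, together with the norm defined by integral automorphic forms. In particular this norm sees the Hodge parameters relating different embeddings of $K$, which Ding's representation $\pi_1(r)$ does not. We assume nothing about the type of $r$, its Hodge filtration, or any residual representation.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$, let $n\ge2$, and put $G=\mathrm{GL}_n(K)$. An $n$-dimensional de Rham representation $r$ of $\mathrm{Gal}_K$ with regular Hodge–Tate weights gives a locally algebraic representation $\pi_{\rm alg}(r)$ of $G$, which depends only on the weights and the Weil–Deligne representation. Suppose $r$ is a local component of a global representation $\rho$ coming from a definite unitary group. The Hecke eigenspace of $\rho$ in the space of $p$-adic automorphic forms is then an admissible unitary Banach representation $\widehat\pi(\rho)$ of $G$. A basic problem of the $p$-adic Langlands program is to locate the Hodge filtration of $r$ in $\widehat\pi(\rho)$.

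For generic non-critical crystabelline $r$, Ding [Di, Thm. 1.1] constructs a locally analytic representation $\pi_1(r)$ with socle $\pi_{\rm alg}(r)$. He embeds it in $\widehat\pi(\rho)$, either in the Taylor–Wiles setting or assuming that an adjoint Selmer group vanishes. When $K=\mathbb Q_p$ it determines $r$. Breuil and Ding [BD] allow critical filtrations, and He [He1, He2] obtains partial results for potentially crystalline and semistable representations.

When $K\ne\mathbb Q_p$, these constructions see each embedding of $K$ separately. In the non-critical crystabelline case they miss $(n-1)([K:\mathbb Q_p]-1)$ parameters. Recovering these is stated as an open problem in [BD, §1], even for $n=2$.

We show that, when $r$ is absolutely irreducible, all its parameters are carried by the *norm* which $\widehat\pi(\rho)$ induces on $\pi_{\rm alg}(r)$. Let $E$ be a sufficiently large coefficient field and $C$ its completed algebraic closure.

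**Theorem 1.1.** (1) (Local correspondence) *There is an additive functor $\mathbf V$, defined purely locally, from admissible unitary Banach representations of $G$ over $E$ to $C[\mathrm{Gal}_K]$-modules. It preserves injections.*

(2) (Local-global compatibility) *Let $\rho$ be an absolutely irreducible global representation as in §4.1, with local component $r$.*

- (a) *If $\Pi\subset\widehat\pi(\rho)$ is a closed subrepresentation, every simple subquotient of $\mathbf V(\Pi)$ is a constituent of $r\otimes_EC$.*
- (b) *If a morphism $f:V\to\widehat\pi(\rho)$ is non-zero on the locally algebraic vectors of $V$, then $\mathbf V(f)\ne0$.*

*In particular, if $r$ is absolutely irreducible, it is determined by any closed subrepresentation of $\widehat\pi(\rho)$ containing a non-zero locally algebraic vector.*

**Corollary 1.2.** *Let $\rho,\rho'$ be as in the theorem, possibly for different CM fields and unitary groups, with local components $r,r'$. Assume that one of $r,r'$ is absolutely irreducible. Let $\pi\ne0$ be a locally algebraic representation embedded in both $\widehat\pi(\rho)$ and $\widehat\pi(\rho')$. If one of the two induced norms on $\pi$ is bounded by a multiple of the other, then $r\cong r'$.*

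The theorem also gives an analogue of the equivalence in [Di, Thm. 1.1(2)]. Let $s$ be an absolutely irreducible $n$-dimensional representation of $\mathrm{Gal}_K$. Consider the $G$-maps $\pi\to V$ with dense image such that $V$ is admissible unitary and all simple subquotients of $\mathbf V(V)$ are isomorphic to $s\otimes C$. Let $\widehat\pi_s$ be the projective limit of these $V$. It depends only on $\pi$ and $s$.

**Corollary 1.3.** *An embedding $\pi\hookrightarrow\widehat\pi(\rho)$ extends continuously to $\widehat\pi_s$ if and only if $s\cong r$.*

**Remark 1.4.** (1) The setting of §4.1 is that of [Di, §4.2.2], without the hypothesis on the Selmer group. A generic non-critical crystabelline $r$ is absolutely irreducible exactly when its Newton and Hodge polygons meet only at their end points. For such $r$ and every $K$, the closure of $\pi_1(r)$ therefore determines $r$, and so does the closure of its socle.

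(2) The idea that Hodge filtrations should correspond to invariant norms is due to Breuil [Br]; see also [BS]. For $\mathrm{GL}_2(\mathbb Q_p)$ it is part of the $p$-adic local Langlands correspondence [CDP]. Scholze [Sc] used the cohomology of the Lubin–Tate tower to recover local Galois representations from spaces of automorphic forms when $n=2$. Liu [Li] extended this to general $n$ under residual hypotheses, with a flatness hypothesis for mod $p$ eigenspaces.

(3) The result has two limitations. First, we do not recover a reducible $r$. For generic ordinary $r$ the closure of $\pi_{\rm alg}(r)$ is a continuous principal series (cf. [BH]), which does not see the extension classes in $r$. Second, we do not prove that the norm depends only on $r$, nor that $\widehat\pi_s$ is an admissible Banach representation.

We now describe the proof. Put $d=n-1$. A unitary Banach representation $V$ defines a sheaf $\mathcal E_V$ of $\widehat{\mathcal O}$-modules on the Lubin–Tate period space $\mathbb P=\mathbb P^d_C$. For admissible $V$, its cohomology is Scholze's functor with scalars extended to $C$. We define $\mathbf V(V)$ as the quotient of $H^d(\mathbb P,\mathcal E_V)$ by the classes which die under some embedding $V\hookrightarrow V'$. The difficulty is to find a class which survives every embedding. For this we prove a vanishing theorem of Kodaira type.

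**Theorem 1.5.** *For every unitary Banach representation $V$ of $G$ and every $j<d$, we have $H^j(\mathbb P,\mathcal E_V(-1))=0$.*

Thus $H^d(\mathbb P,\mathcal E_V(-1))$ is left exact in $V$. A locally algebraic vector gives classes $\xi\in H^d(\mathbb P,\mathcal E_V)$ and $\eta\in H^d(\mathbb P,\mathcal E_V(-1))$ supported at a point. Multiplication by a coordinate sends $\eta$ to $\xi$, and a differential operator sends $\xi$ back to a non-zero multiple of $\eta$. So if $\xi$ is non-zero, it survives every embedding. A global argument then shows that $\xi\ne0$ and identifies the Galois action.

Lan and Pan [LP] combined Bhatt's Kodaira vanishing theorem [Bh] with translation functors to study completed cohomology, and our differential operators are a form of translation functor. Our local systems have infinite rank and are not algebraic, so we prove Theorem 1.5 directly, from the growth of the period map. For $n=2$, classes coming from the coherent cohomology of the Lubin–Tate tower appear in [Pa2] and [LSW].

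## 2. A vanishing theorem on the period space

### 2.1. Notation and preliminaries

Let $\varpi$ be a uniformizer of $K$ and $q$ the cardinality of its residue field. Valuations are normalized by $v(p)=1$. Let $D$ be the central division algebra over $K$ of invariant $1/n$, and $H=D^\times$. We assume that $E$ contains all embeddings of $K$ and splits $D$. We fix one embedding $\sigma:K\hookrightarrow E$.

Let $\mathcal M$ be the Lubin–Tate space of height $n$ at infinite level over $C$. It is perfectoid, and the period map $\mathcal M\to\mathbb P$ is an $H$-equivariant pro-étale $G$-torsor [GH, SW]. A smooth representation $\pi$ of $G$ descends to an étale sheaf $\mathcal F_\pi$ on $\mathbb P$. For a unitary Banach representation $V$ with invariant unit ball $V^0$, put
$$\mathcal E_V(k)=\Big(\varprojlim_m\mathcal F_{V^0/p^m}\otimes_{\mathcal O_E}\mathcal O^+(k)\Big)[1/p],\qquad \mathcal S^j(V)=\Big(\varprojlim_mH^j(\mathbb P,\mathcal F_{V^0/p^m})\Big)[1/p].$$
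Here $\mathcal O^+(k)$ is the standard lattice in the line bundle $\mathcal O(k)$, and we work on the pro-étale site. The sheaf $\mathcal E_V=\mathcal E_V(0)$ is exact in $V$. On an affinoid perfectoid $X$ over $\mathcal M$ it has sections $V\widehat\otimes_E\mathcal O(X)$ and no higher cohomology.

If $V$ is admissible, then $\mathcal S^j(V)$ is an admissible unitary representation of $H$ with a commuting action of $\mathrm{Gal}_K$, and
$$\mathcal S^j(V)\widehat\otimes_EC\cong H^j(\mathbb P,\mathcal E_V).\tag{2.1}$$
This follows from [Sc, Thms. 1.1 and 3.2] by passing to the limit; see also [DR].

### 2.2. Growth of the period map

Let $\mathbb B$ be the open unit polydisc with coordinates $u_1,\dots,u_d$, viewed as a component of the Lubin–Tate space at level zero. Put $u_0=\varpi$ and $u_n=1$. We recall the formulas of [GH, §§5, 21, 23].

The universal formal module has logarithm $f(X)=\sum_jb_jX^{q^j}$, where $b_0=1$, $b_j=0$ for $j<0$, and
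$$\varpi b_j=\sum_{i=1}^nb_{j-i}u_i^{q^{j-i}}\quad(j\ge1).\tag{2.2}$$
Its multiplication by $\varpi$ satisfies
$$[\varpi](X)\equiv u_iX^{q^i}\pmod{(u_0,\dots,u_{i-1},X^{q^i+1})}.\tag{2.3}$$
The limits $\phi_i=\lim_k\varpi^kb_{nk+i}$, for $0\le i\le d$, exist in $\mathcal O(\mathbb B)$. They are homogeneous coordinates for the period map $\mathbb B\to\mathbb P$, which is étale and surjective. So $(\phi_i)_i$ trivializes $\mathcal O(-1)$ on $\mathbb B$, and $\mathcal O^+(-1)$ becomes the sheaf of functions $g$ with all $g\phi_i$ in $\mathcal O^+$.

Put $I=(0,\infty]^d$ and $I_\epsilon=[\epsilon,\infty]^d$. For $y\in I$ let $v_y$ be the Gauss valuation with $v_y(u_i)=y_i$, and set
$$\psi(y)=-\min_iv_y(\phi_i).$$
We have $\psi\ge0$ because $\phi_0(0)=1$. On each $I_\epsilon$, the function $\psi$ is the maximum of finitely many functions $c-\langle m,y\rangle$ with $m\in\mathbb N^d$. Hence it is continuous, convex, and non-increasing in each variable.

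**Lemma 2.1.** (1) *$\psi(y)\to\infty$ as $\min_iy_i\to0$.*

(2) *The quantity $\psi(y)+\min_iv(\phi_i(z))$ is bounded on the set of pairs $(y,z)$, where $y\in I$ and $z$ is a rank one point of $\mathbb B$ with $\min(v(u_i(z)),1)=\min(y_i,1)$ for all $i$.*

*Proof.* (1) By monotonicity it suffices to show that $\phi_0$ is unbounded on the $u_i$-axis, for each $i$. On this axis, (2.2) writes $b_j$ as a sum over the ordered decompositions of $j$ into parts $i$ and $n$. A decomposition with $e$ parts contributes $\varpi^{-e}\prod_s u_i^{q^s}$, where $s$ runs over the partial sums preceding a part $i$. Distinct decompositions of $j$ give distinct monomials.

Take $nm$ parts $i$ followed by parts $n$. The resulting monomial has coefficient $\varpi^{-(n-i)m}$ in $\varpi^kb_{nk}$ for all $k\ge im$, hence in $\phi_0$. These coefficients are unbounded.

(2) Specialize at $z$, and let $\|\cdot\|_R$ be the Gauss norm of radius $R<1$ in $X$. By (2.3),
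$$\|[\varpi]\|_R=\max_{0\le i\le n}|u_i(z)|R^{q^i}.$$
Since $|u_0|\ge|p|$, this depends only on the numbers $\min(v(u_i(z)),1)$. The same is true of $\|f\|_R$, because $f=\lim\varpi^{-m}[\varpi^m]$ and the Gauss norms of series without constant term compose.

Put $\beta=\limsup_j|\varpi|^{j/n}|b_j|=\max_i|\varpi|^{i/n}|\phi_i(z)|$ and $R_k=|p|^{q^{-k}}$. Then
$$|\varpi|^{k/n}\|f\|_{R_k}=\max_j\big(|\varpi|^{j/n}|b_j|\big)\cdot|\varpi|^{(k-j)/n}|p|^{q^{j-k}}.$$
The second factor is at most a constant $c_1$ depending only on $K$ and $n$. It equals $|p|$ for $j=k$, and tends to $0$ as $k\to\infty$ with $j$ fixed. So the limit superior of the left side lies between $|p|\beta$ and $c_1\beta$. Apply this both to $z$ and to the Gauss point $v_y$. ∎

### 2.3. A lemma on convex sets

For $c\in\mathbb R$ and $m\in\mathbb R^d$, consider $h(y)=c+\langle m,y\rangle$ on the open subset of $I$ where $y_i<\infty$ whenever $m_i\ne0$. In this subset put
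$$O_a=\{h-\psi>a\}\quad(a=0,1),\qquad S_{c,m}=O_0\smallsetminus O_1.$$

**Lemma 2.2.** *For every $\epsilon>0$ there is $\epsilon'\in(0,\epsilon)$ such that the restriction*
$$H^j_c(S_{c,m}\cap I_{\epsilon'},\mathbb F_p)\to H^j_c(S_{c,m}\cap I_\epsilon,\mathbb F_p)$$
*is zero for all $c$, all $m$ and all $j<d$.*

*Proof.* Let $M$ be the maximum of $\psi$ on $I_{\epsilon/2}$. By Lemma 2.1(1), choose $\epsilon'$ so that $\psi\ge2M+2$ outside $I_{\epsilon'}$. Write $S=S_{c,m}$ and $\Lambda=\{h\le M+1\}$. There are closed inclusions
$$S\cap I_\epsilon\subset S\cap\Lambda\subset S\cap I_{\epsilon'}.$$
So we are done whenever $R\Gamma_c(O_a\cap\Lambda)=0$ for $a=0,1$.

Suppose some $m_i$ is zero. The non-empty fibres of the projection of $O_a\cap\Lambda$ which forgets $y_i$ are half-open intervals $(b,\infty]$. These have no compactly supported cohomology, so we are done.

Suppose all $m_i$ are non-zero. Then the $O_a$ are convex open subsets of $\mathbb R^d$. A non-empty convex open set has $R\Gamma_c=\mathbb F_p[-d]$, and an inclusion of two such sets induces an isomorphism. If $O_1\not\subset\Lambda$, apply this to $O_a\smallsetminus\Lambda\subset O_a$. It gives $R\Gamma_c(O_a\cap\Lambda)=0$ for $a=0,1$.

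We may therefore assume $O_1\subset\Lambda$. We may also assume that there is a point $y\in O_0\cap I_\epsilon$, since otherwise the target is zero. We claim that $O_0\subset I_{\epsilon'}$. If $y'\in O_0\smallsetminus I_{\epsilon'}$, then $h(y')>2M+2$, while $h(y)>0$. The midpoint $y''$ lies in $I_{\epsilon/2}$, and
$$h(y'')>M+1\ge\psi(y'')+1.$$
Thus $y''\in O_1\smallsetminus\Lambda$, a contradiction.

Hence $S\cap I_{\epsilon'}=S$. Its cohomology is the cone of $R\Gamma_c(O_1)\to R\Gamma_c(O_0)$, which is $0$ or $\mathbb F_p[-d]$. So the source vanishes for $j<d$. ∎

### 2.4. Proof of Theorem 1.5

Let $\widetilde{\mathbb B}\to\mathbb B$ be the $\mathbb Z_p^d$-torsor obtained by extracting all $p$-power roots of the $1+u_i$. It is the perfectoid open polydisc, with coordinates $t_i^{1/p^\infty}$ satisfying $t_i\equiv u_i\pmod p$ [SW, §3.1].

Let $\mathrm{trop}:\widetilde{\mathbb B}\to I$ be the continuous map given by $(v(t_i))_i$ on maximal generalizations. Let $\mathcal L^+\subset\widehat{\mathcal O}$ be the sheaf of functions $g$ such that $g\,at^m\in\widehat{\mathcal O}^+$ for every monomial $au^m$ of every $\phi_i$. It is an invertible $\widehat{\mathcal O}^+$-module, given at rank one points by $v(g)\ge\psi\circ\mathrm{trop}$.

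**Proposition 2.3.** *Let $\mathcal Y\to\widetilde{\mathbb B}$ be pro-finite étale. Any direct sum of copies of $\mathcal L^+/p$ has almost zero cohomology on $\mathcal Y$ in degrees $j<d$.*

*Proof.* Fix compatible $p$-power roots of $p$. They define a flat map from $k_0=\mathbb F_p[T^{1/p^\infty}]/(T)$ to $\mathcal O_C/p$. For $c\in\mathbb Z[1/p]$ and $m\in\mathbb Z[1/p]^d$, the monomial $p^ct^m$ is a section of $\mathcal L^+$ above $O_0$, and of $p\mathcal L^+$ above $O_1$. Write $\mathbb F_{c,m}$ for the constant sheaf $\mathbb F_p$ on $S_{c,m}$, extended by zero. We obtain a map
$$\mathcal O_C/p\otimes_{k_0}\bigoplus_{c,m}\mathbb F_{c,m}\longrightarrow R\,\mathrm{trop}_*(\mathcal L^+/p),\tag{2.4}$$
where $T^a$ acts by shifting $c$ to $c+a$.

We check on stalks that (2.4) is an almost isomorphism. The stalk at $y$ is a colimit over shrinking polyannuli, with a disc in the direction $i$ when $y_i=\infty$. These are affinoid perfectoid, and monomials form an orthogonal basis of their functions. On them $\mathcal L^+$ lies between the lattices $v(g)\ge\psi(y)\pm\delta$, with $\delta\to0$. So higher cohomology is almost zero in the colimit. In degree zero both sides are almost
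$$\bigoplus_m\ \{at^m:v(a)+\langle m,y\rangle>\psi(y)\}\big/\{at^m:v(a)+\langle m,y\rangle>\psi(y)+1\},$$
the sum being over those $m$ with $m_i=0$ whenever $y_i=\infty$.

For rational $\epsilon>0$, let $\widetilde{\mathbb B}_\epsilon$ be the affinoid perfectoid polydisc $\{v(t_i)\ge\epsilon\}$. Cohomology on the compact space $I_\epsilon$ commutes with direct sums and flat base change. By (2.4) on $\widetilde{\mathbb B}_\epsilon$ and $\widetilde{\mathbb B}_{\epsilon'}$, and by Lemma 2.2, the map
$$H^j(\widetilde{\mathbb B}_{\epsilon'},\mathcal L^+/p)\to H^j(\widetilde{\mathbb B}_\epsilon,\mathcal L^+/p)$$
is almost zero for $j<d$.

Let $\mathcal Y_\epsilon$ be the preimage of $\widetilde{\mathbb B}_\epsilon$. By almost purity, $\mathcal O^+(\mathcal Y_\epsilon)/p$ is almost flat over $\mathcal O^+(\widetilde{\mathbb B}_\epsilon)/p$. A finite rational cover trivializing $\mathcal L^+$ shows that cohomology on $\mathcal Y_\epsilon$ is almost the base change of cohomology on $\widetilde{\mathbb B}_\epsilon$. So the same transition maps are almost zero for $\mathcal Y$, and also for direct sums of copies of $\mathcal L^+/p$. Taking $R\varprojlim$ as $\epsilon\to0$ proves the proposition. ∎

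*Proof of Theorem 1.5.* Let $\mathcal M^0\subset\mathcal M$ be the preimage of $\mathbb B$, and consider the pro-étale cover $\mathcal M^0\times_{\mathbb B}\widetilde{\mathbb B}\to\mathbb P$. Via the first projection, each term of its Čech nerve is a disjoint union of pro-finite étale covers of $\widetilde{\mathbb B}$. On each term, $\mathcal F_{V^0/p^m}\otimes\mathcal O^+(-1)$ is a direct sum of copies of $\mathcal O^+(-1)/p^m$.

By Lemma 2.1(2), there is an integer $c$ with $p^c\mathcal L^+\subset\widehat{\mathcal O}^+(-1)\subset p^{-c}\mathcal L^+$. Proposition 2.3 and dévissage show that $p^{2c+1}$ kills the cohomology of each term in degrees $<d$. Hence $p^{(2c+1)d}$ kills $H^j(\mathbb P,\mathcal F_{V^0/p^m}\otimes\mathcal O^+(-1))$ for $j<d$ and all $m$. Take the derived limit over $m$ and invert $p$. ∎

## 3. Locally algebraic vectors and point classes

### 3.1. Lowering operators

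In this subsection $\mathbb P$ is the algebraic projective space, with coordinates $x_1,\dots,x_n$. Identify $\mathfrak h=D\otimes_{K,\sigma}C$ with $\mathfrak{gl}_n$, acting through $E_{ij}=x_i\,\partial/\partial x_j$.

The stabilizer of $o=(1:0:\dots:0)$ has Levi quotient $\mathfrak l=\mathfrak{gl}_1\times\mathfrak{gl}_{n-1}$. Its nilradical $\mathfrak n$ is spanned by the $E_{i1}$ with $i\ge2$. Let $\mathfrak n^0\subset\mathcal O\otimes\mathfrak h$ be the homogeneous bundle with fibre $\mathfrak n$, and let $\mathcal D$ be the quotient of $\mathcal O\otimes U(\mathfrak h)$ by the ideal it generates. A $\mathcal D$-module is thus an $\mathcal O$-module with a Leibniz action of $\mathfrak h$ which is killed by $\mathfrak n^0$. The fibre of $\mathcal D$ at $o$ is $U(\mathfrak h)/\mathfrak nU(\mathfrak h)$.

The centre $Z(\mathfrak l)$ of $U(\mathfrak l)$ gives $\mathrm{GL}_n$-invariant central sections of $\mathcal D$. Write
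$$Z(\mathfrak l)=C[\lambda_1,\dots,\lambda_n]^{S_{n-1}},$$
where $S_{n-1}$ permutes $\lambda_2,\dots,\lambda_n$, and $\lambda_i=\mu_i+n-i$ on the $\mathfrak l$-module of highest weight $\mu$. The centre $Z(\mathfrak h)$ maps into $Z(\mathfrak l)$ by the Harish-Chandra homomorphism.

For dominant $\mu$, let $L(\mu)$ be the irreducible representation of $\mathfrak h$ of highest weight $\mu$. Let $\mathcal W_\mu$ be the homogeneous bundle with fibre $L(\mu)/\mathfrak nL(\mu)$. It is a $\mathcal D$-module with global sections $L(\mu)$, on which $\lambda_i=\mu_i+n-i$. Put
$$R(X)=\prod_{i\ge2}(X-\lambda_i),\qquad\Delta_k=R(\lambda_1+k)\in Z(\mathfrak l).$$
If $\mathcal Q$ is a $\mathcal D$-module, we let $\Delta_k$ act on every twist of $\mathcal Q$ through its $\mathcal O$-linear action on $\mathcal Q$.

**Lemma 3.1.** *There are $C$-linear maps $\nabla_j:\mathcal Q(k)\to\mathcal Q(k-1)$, for $1\le j\le n$, natural in the $\mathcal D$-module $\mathcal Q$, such that*
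$$\sum_j\nabla_jx_j=\Delta_k\ \text{ on }\mathcal Q(k-1),\qquad\sum_jx_j\nabla_j=\Delta_{k-1}\ \text{ on }\mathcal Q(k).$$

*Proof.* Twisting by $\mathcal O(k)$ adds $k$ to $\lambda_1$ and does not change $R$, so we may take $k=0$. Let the matrix $\Omega=(E_{ij})$ act on $\mathcal Q^n$, and let $\iota:\mathcal Q(-1)\to\mathcal Q^n$ be the injection $s\mapsto(x_is)_i$. On $\mathcal Q$ we have
$$\sum_jx_jE_{ij}=x_i(\lambda_1-d).$$
Indeed both sides are equivariant, and they agree in the fibre of $\mathcal D$ at $o$, where $E_{11}=\lambda_1-d$. The Leibniz rule then gives $\Omega\iota=\iota\lambda_1$. It also shows that $\Omega$ is $\mathcal O$-linear on the cokernel of $\iota$.

We claim that $R(\Omega)$ kills this cokernel. It suffices to treat $\mathcal Q=\mathcal D$, and by equivariance to look at the fibre at $o$. There $\Omega$ is the matrix $(E_{ij})_{i,j\ge2}$, and the claim is the characteristic identity of $\mathfrak{gl}_{n-1}$ [Mo, §7.2].

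We can therefore define $\nabla_j$ by $R(\Omega)_{ij}=x_i\nabla_j$. The first formula follows from $R(\Omega)\iota=\iota R(\lambda_1)$.

Next, $\sum_jx_j\nabla_j=\mathrm{tr}\,R(\Omega)$ lies in $Z(\mathfrak l)$, since each $\mathrm{tr}\,\Omega^a$ lies in $Z(\mathfrak h)$. We compute it on $\mathcal W_\mu$ for strictly dominant $\mu$. On $L(\mu)^n$, the operator $R(\Omega)$ has image in $H^0(\mathcal W_\mu(-1))=L(\mu-e_1)$, and acts there by $R(\lambda_1)$. Taking traces, $\mathrm{tr}\,R(\Omega)$ acts by
$$R(\lambda_1)\,\frac{\dim L(\mu-e_1)}{\dim L(\mu)}=R(\lambda_1-1),$$
by Weyl's dimension formula. Such $\mu$ are Zariski dense, which gives the second formula. ∎

### 3.2. Locally analytic cochains

Call a Banach representation of a compact open subgroup of $H$ *acyclic* if its higher locally analytic vectors vanish. Admissible representations are acyclic [Pa1, §2.2].

Higher locally analytic vectors are the colimit of the cohomology of a sequence of Banach complexes. If the colimit vanishes in some degree, the Baire and open mapping theorems show that the cocycles of each complex become coboundaries in one fixed later complex, through a continuous linear map. Hence acyclicity is preserved by completed tensor product with a Banach space carrying the trivial action.

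We use the following result of geometric Sen theory. It is [DR, Thm. 1.5] applied to the Drinfeld tower, and it extends results of [Pa1] and [RC].

**Theorem 3.2.** *The space $\mathcal M$ has a basis of affinoid perfectoid open subsets $X$ such that $\mathcal O(X)$ is acyclic and $\mathfrak n^0$ kills its $H$-locally analytic vectors.*

Fix a closed polydisc $\mathcal U$ around $o$ in $\{x_1\ne0\}$. Since $\mathbb P$ is quasi-compact and separated, we can refine the Čech nerve of $\mathcal M\to\mathbb P$ to a hypercover $X_\bullet$ with two properties:

- each $X_a$ is a finite disjoint union of spaces $X\times\Sigma$, with $X$ as in Theorem 3.2 and $\Sigma$ profinite;
- each such $X$ maps into $\mathcal U$, or into $\{x_i\ne0\}$ for some $i\ge2$.

Only the levels $a\le d+1$ will matter. A compact open subgroup of $H$ acts on all of them, trivially on the sets $\Sigma$. Put
$$Q^\bullet(k)=\Gamma(X_\bullet,\mathcal E_V(k))^{\rm la}.$$
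On each summand some $x_i$ is invertible, so $Q^\bullet(k)$ is the complex of global sections of the $k$-th twist of a complex of quasi-coherent sheaves on the algebraic projective space. These sheaves are $\mathcal D$-modules, as one sees from Theorem 3.2 by applying continuous linear forms on $\mathcal C(\Sigma,V)$. So Lemma 3.1 gives maps of complexes $\nabla_j:Q^\bullet(k)\to Q^\bullet(k-1)$.

**Lemma 3.3.** *If $V$ is admissible and $j\le d$, the map $H^j(Q^\bullet(0))\to H^j(\mathbb P,\mathcal E_V)$ is injective.*

*Proof.* The Banach complex $A^\bullet=\Gamma(X_\bullet,\mathcal E_V)$ computes the cohomology of $\mathcal E_V$. Its terms are finite sums of spaces $\mathcal O(X)\widehat\otimes_E\mathcal C(\Sigma,V)$, so they are acyclic. By (2.1), its cohomology groups $H^j$ are acyclic Banach representations.

The map from the cocycles $Z^j$ to $H^j$ is continuous, since integral cocycles give integral classes. So the coboundaries $B^j$ are closed. The sequences
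$$0\to B^j\to Z^j\to H^j\to0,\qquad0\to Z^j\to A^j\to B^{j+1}\to0$$
show by induction on $j$ that $B^j$ and $Z^j$ are acyclic. They therefore stay exact on locally analytic vectors, and $H^j(Q^\bullet(0))=(H^j)^{\rm la}$. ∎

### 3.3. Point classes

Let $L$ be an irreducible algebraic representation of $\mathrm{Res}_{K/\mathbb Q_p}\mathrm{GL}_n$ over $E$. Let $G_1\subset G$ be compact open, and let $\alpha:L\to V$ be $G_1$-equivariant. The map $\mathcal M/G_1\to\mathbb P$ is étale, so we can choose $\mathcal U$ small enough to lift to an open subset of $\mathcal M/G_1$. Over $\mathcal U$, the map $\alpha$ then induces $\mathcal F_L\otimes_E\widehat{\mathcal O}\to\mathcal E_V$, equivariantly for an open subgroup of $H$.

Let $\mathcal T$ be the rational Tate module of the universal formal module, a $K$-local system on $\mathbb P$. Let $M_\tau$ be the component of the covariant Dieudonné module over $C$ at an embedding $\tau$ of $K$. Thus $M_\sigma=H^0(\mathbb P,\mathcal O(1))$. After trivializing Tate twists, the Hodge and Hodge–Tate sequences [SW] give $H$-equivariant exact sequences
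$$0\to\mathcal K\to M_\sigma\otimes\mathcal O\to\mathcal O(1)\to0,\qquad0\to\mathcal O(1)\otimes\widehat{\mathcal O}\to\mathcal T\otimes_\sigma\widehat{\mathcal O}\to\mathcal K\otimes\widehat{\mathcal O}\to0,$$
and isomorphisms $\mathcal T\otimes_\tau\widehat{\mathcal O}\cong M_\tau\otimes\widehat{\mathcal O}$ for $\tau\ne\sigma$.

The bundle $\mathcal F_L\otimes\widehat{\mathcal O}$ is a tensor product of Schur functors of the $\mathcal T\otimes_\tau\widehat{\mathcal O}$. Let $\mu$ be the dominant weight at $\sigma$. By the second sequence, the factor at $\sigma$ has the subbundle $\mathcal O(\mu_1)\otimes\mathbb S_{(\mu_2,\dots,\mu_n)}\mathcal K$. By the first sequence, this is $\mathcal W_\mu$. So $\mathcal F_L\otimes\widehat{\mathcal O}$ has a subbundle $\mathcal W_\mu\otimes L'\otimes\widehat{\mathcal O}$, where $L'$ is an algebraic representation of $H$ killed by $\mathfrak h$.

Fix a global section of $\mathcal W_\mu\otimes L'$ which does not vanish at $o$, and let $w_\alpha\in\mathcal E_V(\mathcal U)$ be its image. This section is locally analytic. If $\alpha\ne0$, it does not vanish above $o$. Moreover
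$$\Delta_kw_\alpha=c_kw_\alpha,\qquad c_k=\prod_{i\ge2}(\mu_1-\mu_i+i-1+k),\tag{3.1}$$
and $c_k\ne0$ for all $k\ge0$.

Let $\mathrm{Kos}=[\mathcal O\to\mathcal O(1)^d\to\dots\to\mathcal O(d)]$ be the Koszul complex of $x_2,\dots,x_n$, in degrees $0$ to $d$. It is contractible wherever one of these coordinates is invertible. So the hypercohomology of $\mathcal E_V(k)\otimes\mathrm{Kos}$ on $\mathbb P$ equals that on $\mathcal U$, and the section $x_1^{d+k}w_\alpha$ defines a class of degree $d$. Project along $\mathrm{Kos}\to\mathcal O$. For $k=0$ and $k=-1$ we obtain the *point classes*
$$\xi_\alpha\in H^d(\mathbb P,\mathcal E_V),\qquad\eta_\alpha\in H^d(\mathbb P,\mathcal E_V(-1)).$$
A morphism $f:V\to V'$ sends them to $\xi_{f\alpha}$ and $\eta_{f\alpha}$.

**Proposition 3.4.** *Let $V$ be admissible.*

1. *$\xi_\alpha=0$ if and only if $\eta_\alpha=0$.*
2. *If $\xi_\alpha\ne0$ and $f:V\hookrightarrow V'$ is an embedding into an admissible unitary representation, then $\xi_{f\alpha}\ne0$.*
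3. *Suppose $\alpha\ne0$, and suppose some $\theta\in\mathrm{End}_G(V)$ satisfies $\theta\alpha\in E^\times\alpha$ and kills $\mathcal S^j(V)$ for all $j<d$. Then $\xi_\alpha\ne0$.*

*Proof.* The second property of $X_\bullet$ shows that restricting $X_\bullet$ to $\mathcal U$ does not change the cohomology of $Q^\bullet(k)\otimes\mathrm{Kos}$. So $x_1^{d+k}w_\alpha$ also defines a class $\kappa_k\in H^d(Q^\bullet(k)\otimes\mathrm{Kos})$. The classes $\kappa_0$ and $\kappa_{-1}$ project to lifts $\tilde\xi\in H^d(Q^\bullet(0))$ and $\tilde\eta\in H^d(Q^\bullet(-1))$ of $\xi_\alpha$ and $\eta_\alpha$. By (3.1), $\Delta_i$ acts on all these classes by $c_i$.

(1) We have $x_1\tilde\eta=\tilde\xi$, so $\eta_\alpha=0$ implies $\xi_\alpha=0$. For $j\ge2$, multiplication by $x_j$ is null-homotopic on $\mathrm{Kos}$, so $x_j\tilde\eta=0$. Lemma 3.1 gives
$$\nabla_1\tilde\xi=\sum_j\nabla_jx_j\tilde\eta=c_0\tilde\eta.$$
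If $\xi_\alpha=0$, then $\tilde\xi=0$ by Lemma 3.3, and hence $\eta_\alpha=0$.

(2) Theorem 1.5 for $V'/V$ shows that $H^d(\mathbb P,\mathcal E_V(-1))\to H^d(\mathbb P,\mathcal E_{V'}(-1))$ is injective. Apply (1) to $V$ and to $V'$.

(3) Evaluate at a $C$-point of $X_0$ above $o$. Since $x_2,\dots,x_n$ vanish there, this defines a map $H^d(Q^\bullet(0)\otimes\mathrm{Kos})\to V\widehat\otimes_EC$. It sends $\kappa_0$ to the value of $w_\alpha$. Hence $\kappa_0\ne0$.

Let $j<d$. By Lemma 3.3 and (2.1), $\theta$ kills $H^j(Q^\bullet(0))$. The relation $\Delta_{k-1}=\sum_ix_i\nabla_i$ then shows, by induction on $k\ge0$, that $\theta\Delta_0\cdots\Delta_{k-1}$ kills $H^j(Q^\bullet(k))$.

The kernel of $H^d(Q^\bullet(0)\otimes\mathrm{Kos})\to H^d(Q^\bullet(0))$ is filtered by subquotients of sums of the groups $H^{d-k}(Q^\bullet(k))$, for $1\le k\le d$. It is therefore killed by $(\theta\Delta_0\cdots\Delta_{d-1})^d$. This operator multiplies $\kappa_0$ by a non-zero scalar. So $\tilde\xi\ne0$, and $\xi_\alpha\ne0$ by Lemma 3.3. ∎

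### 3.4. Construction of the functor

Let $V$ be admissible unitary. Let $\mathrm{Gal}_K$ act $C$-linearly on $\mathcal S^d(V)\widehat\otimes_EC$ through the first factor. Call a class *effaceable* if it is killed by some embedding $V\hookrightarrow V'$ with $V'$ admissible unitary. Define
$$\mathbf V(V)=\big(\mathcal S^d(V)\widehat\otimes_EC\big)\big/\{\text{effaceable classes}\}.$$

Admissible unitary representations form an abelian category, so push-outs of embeddings are embeddings. It follows that the effaceable classes form a submodule, and that morphisms preserve them. If a class becomes effaceable after an embedding, it was already effaceable. So $\mathbf V$ is an additive functor which preserves injections. This proves Theorem 1.1(1).

By Proposition 3.4(2), a non-zero point class $\xi_\alpha$ has non-zero image in $\mathbf V(V)$.

## 4. Local-global compatibility

### 4.1. The setting

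Let $F/F^+$ be a CM extension in which all places above $p$ split. Let $\mathbf G/F^+$ be a totally definite unitary group with $\mathbf G_F\cong\mathrm{GL}_n$. Fix a place $\wp\mid p$ of $F^+$ and a place $\widetilde\wp\mid\wp$ of $F$ with $F_{\widetilde\wp}=K$. This identifies $\mathbf G(F^+_\wp)$ with $G$.

Let $U^\wp=\prod_{v\ne\wp}U_v$ be a compact open subgroup of $\mathbf G(\mathbb A^{\infty,\wp})$. Let $W$ be an invariant lattice in a finite-dimensional locally algebraic representation of $\prod_{v\mid p,\,v\ne\wp}U_v$. Let $\widehat S^0$ be the module of continuous functions $f:\mathbf G(F^+)\backslash\mathbf G(\mathbb A^\infty)\to W$ with $f(gu)=u^{-1}f(g)$ for $u\in U^\wp$. Then $\widehat S=\widehat S^0[1/p]$ is an admissible unitary representation of $G$. Shrinking $U^\wp$ only enlarges $\widehat S$, so we assume that its prime-to-$p$ part is neat.

At a split place $\tilde v\nmid p$ where the level is hyperspecial, we have the Hecke polynomial
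$$P_{\tilde v}(X)=\sum_{j=0}^n(-1)^jq_{\tilde v}^{j(j-1)/2}T_{\tilde v}^{(j)}X^{n-j}.$$
Let $\mathbb T\subset\mathrm{End}_G(\widehat S^0)$ be the completed Hecke algebra generated by these operators. The Galois representations attached to classical forms interpolate to a continuous $n$-dimensional determinant of $\mathrm{Gal}_F$ with values in $\mathbb T$ [Ch]. The geometric Frobenius at $\tilde v$ has characteristic polynomial $P_{\tilde v}$.

We consider an absolutely irreducible $\rho:\mathrm{Gal}_F\to\mathrm{GL}_n(E)$ attached to a continuous homomorphism $\mathbb T\to E$. We write $\widehat\pi(\rho)\subset\widehat S$ for its eigenspace, and put $r=\rho|_{\mathrm{Gal}_K}$.

Let $\mathbf G'$ be the inner form of $\mathbf G$ which is $D^\times$ at $\wp$, has signature $(n-1,1)$ at the real place matching $\sigma$, and agrees with $\mathbf G$ elsewhere. It is the unitary group of a division algebra over $F$. For compact open $J\subset H$, let $Y_J/F$ be its Shimura variety of level $JU^\wp$. It is smooth and projective of dimension $d$. All cohomology of $Y_J$ below is geometric étale cohomology. We recall three known facts.

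*Uniformization.* By [Va] (see also [RZ, Thm. 6.50]), the analytification of $Y_J$ over $C$ is
$$\mathbf G(F^+)\backslash\big(\mathcal M/J\times\mathbf G(\mathbb A^{\infty,\wp})/U^\wp\big),$$
compatibly with Hecke operators and descent data. Let $\mathbb L$ be an $\mathcal O_D^\times$-stable lattice in an algebraic representation of $H$. As in [Sc, Thm. 6.2] and [Li, Thm. 1.1], we get
$$R\Gamma(Y_J,W\otimes\mathbb L/p^m)\cong R\Gamma\big(J,R\Gamma(\mathbb P,\mathcal F_{\widehat S^0/p^m})\otimes\mathbb L\big).$$
So $\mathbb T$ acts continuously on the cohomology of $Y_J$, and there is a $\mathbb T[\mathrm{Gal}_K]$-linear isomorphism
$$\mathcal S^j(\widehat S)\cong\Big(\varprojlim_m\varinjlim_JH^j(Y_J,W/p^m)\Big)[1/p].\tag{4.1}$$

*Moduli interpretation.* Choose one place of $F$ above each $p$-adic place of $F^+$. The embeddings inducing these places form a CM type stable under $\mathrm{Gal}_{\mathbb Q_p}$. If $F'$ is the compositum of its reflex field with $F$, then $\mathrm{Gal}_K\subset\mathrm{Gal}_{F'}$.

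Let $\mathbf Z$ be the torus of elements of $F^\times$ with rational norm to $F^+$, with the Shimura datum given by this CM type or its conjugate. As in [RSZ], the product $Y_J\times\mathrm{Sh}(\mathbf Z)$ is of PEL type over $F'$. At suitable levels it is open and closed in the product of $\mathrm{Sh}(\mathbf Z)$ with Kottwitz's Shimura variety for the similitude group of $\mathbf G'$ [De, 1.15].

*Classical cohomology.* Let $\mathbb L$ have highest weight $\nu$ at $\sigma$ and $0$ at the other embeddings. Then $\mathbb T$ acts semisimply on $H^d(Y_J,W\otimes\mathbb L)\otimes\overline E$. Let $N$ be an eigenspace, and $\rho_N$ the semisimple representation attached to its eigensystem. Then:

- (i) every constituent of $N|_{\mathrm{Gal}_{F'}}$ is a constituent of $\rho_N|_{\mathrm{Gal}_{F'}}$;
- (ii) for $g$ in some open subgroup of $\mathrm{Gal}_{F'}$, the characteristic polynomial of $\rho_N(g)$ annihilates $g$ on $N$;
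- (iii) $N$ and $\rho_N$ are Hodge–Tate at $\widetilde\wp$, and the $\sigma$-weights of $\rho_N$ are the numbers $\nu_i+n-i$, up to a common sign and shift.

For the similitude group, (i) is Kottwitz's theorem [Ko, Thm. 1], (ii) follows from the congruence relation [We], and (iii) is the standard computation of Hodge–Tate weights (see [HT, §VII.1]). They pass to $Y_J$ through the open and closed immersion above.

Sign conventions could replace $\rho_N$ by its complex conjugate in these statements. That amounts to composing the action of $G$ on $\mathcal M$ with $g\mapsto{}^tg^{-1}$. We fix this choice once, independently of the global data, so that (i)–(iii) hold as written.

### 4.2. Cohomology outside the middle degree

Let $\ell\ne p$ be a prime which splits completely in $F$ and above which the level is hyperspecial. Let $\tilde v\mid\ell$. Write formally $P_{\tilde v}(X)=\prod_i(X-a_i)$, and put
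$$\theta=\prod_{i\ne j}(a_i-\ell a_j)\in\mathbb T.$$
The next lemma is a uniform variant of an argument of Boyer [Bo].

**Lemma 4.1.** *The operator $\theta^d$ kills $H^j(Y_J,W\otimes\mathbb L/p^m)$ for all $j\ne d$ and all $J$, $\mathbb L$, $m$.*

*Proof.* Transposing $\theta$, or replacing $\tilde v$ by its conjugate, multiplies $\theta$ by an invertible operator. By Poincaré duality it suffices to treat $j<d$. We may replace $Y_J$ by $Y_J\times\mathrm{Sh}(\mathbf Z)$, and then by its smooth projective reduction $\overline Y$ at a place above $\tilde v$.

The integral model carries a one-dimensional $\ell$-divisible group $\mathcal G$ of height $n$. The Hecke operators at $\tilde v$ are finite flat correspondences given by isogenies of $\mathcal G$ (cf. [HT, §III.4]). They preserve the strata $\overline Y_h$, for $1\le h\le n$, on which the connected part $\mathcal G^0$ has height $h$.

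The stratum $\overline Y_1$ is the ordinary locus. It is affine, since it is the non-vanishing locus of the Hasse invariant. So $H^j_c(\overline Y_1)=0$ for $j<d$. There are $d$ other strata, and it remains to show that $\theta$ kills $H^*_c(\overline Y_h)$ for $h\ge2$.

Let $T(\ell^e)$ be the sum over all subgroups of $\mathcal G$ of order $\ell^e$. The classical identity in the Hecke algebra of $\mathrm{GL}_n$ reads
$$\sum_eT(\ell^e)s^e=\prod_i(1-a_is)^{-1}.$$
On the perfection of $\overline Y_h$ we have $\mathcal G=\mathcal G^0\times\mathcal G^{\rm et}$. Let $\Phi$ be the correspondence which divides by the kernel of Frobenius in $\mathcal G^0$. Let $T^{\rm et}(\ell^b)$ be the sum over the subgroups of $\mathcal G^{\rm et}$ of order $\ell^b$. These correspondences commute.

The action of a finite flat correspondence on $H^*_c$ depends only on its multiplicities at geometric points. We compute these by lifting a point to characteristic zero. The reduction of a finite subgroup $A$ of the lift depends only on the order of $A\cap\mathcal G^0$ and on the image of $A$ in $\mathcal G^{\rm et}$.

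The finite subgroups of $(\mathbb Q_\ell/\mathbb Z_\ell)^h$, counted by order, have generating series $\prod_{k<h}(1-\ell^ks)^{-1}$. Given $A\cap\mathcal G^0$ and an image of order $\ell^b$, there are $\ell^{hb}$ choices of $A$. So on $H^*_c(\overline Y_h)$,
$$\sum_eT(\ell^e)s^e=\prod_{k=0}^{h-1}(1-\ell^k\Phi s)^{-1}\cdot\sum_bT^{\rm et}(\ell^b)(\ell^hs)^b.$$
The last sum is the inverse of a polynomial of degree $n-h$. Hence $P_{\tilde v}(X)$ is divisible by $(X-\Phi)(X-\ell\Phi)$ in a commutative ring of operators. This gives $\theta=0$. ∎

**Lemma 4.2.** *The place $\tilde v$ can be chosen so that $\theta$ acts on $\widehat\pi(\rho)$ by a non-zero scalar.*

*Proof.* Let $\varepsilon$ be the cyclotomic character, and let $\mathbf A$ be the Zariski closure of the image of $\rho\oplus\varepsilon$. It is reductive. Suppose that every choice of $\tilde v$ gives zero. By Chebotarev's theorem, every $g\in\mathbf A^\circ$ then has two eigenvalues in $\rho$ with ratio $\varepsilon(g)$. So two weights of a maximal torus in $\rho$ differ by $\varepsilon$.

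The character $\varepsilon$ is non-trivial on the connected centre of $\mathbf A^\circ$. Averaging over $\mathbf A/\mathbf A^\circ$, we find a cocharacter which is central in $\mathbf A$ and pairs non-trivially with $\varepsilon$. By Schur's lemma it acts by scalars in $\rho$. This is a contradiction. ∎

We fix such a $\tilde v$ from now on.

### 4.3. The Galois action

The next lemma replaces semisimplicity of the cohomology of $Y_J$. The use of congruence relations together with Hodge–Tate cocharacters follows Nekovář [Ne].

**Lemma 4.3.** *Choose $\nu$ so that the differences $(\nu_i-i)-(\nu_j-j)$, for $i\ne j$, are pairwise distinct. Let $N$ be an eigenspace as in §4.1. If $b\in\overline E[\mathrm{Gal}_K]$ kills $\rho_N$, then $b^n$ kills $N$.*

*Proof.* Extend scalars to $C$. Let $\mathbf A$ be the Zariski closure of the image of $\mathrm{Gal}_{F'}$ on $\rho_N\oplus N$, and let $\mathfrak u$ be the Lie algebra of its unipotent radical. Since $\rho_N$ is semisimple, $\mathfrak u\subset\mathrm{End}(N)$. Property (ii) holds for all elements of $\mathbf A^\circ$.

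Let $\chi$ be the Hodge–Tate cocharacter of $\mathbf A$ at $\sigma$, with weights $k_1,\dots,k_n$ on $\rho_N$. By (ii), $N=\bigoplus_iN_i$ with $N_i$ of weight $k_i$. By (iii), the differences $k_i-k_j$ for $i\ne j$ are non-zero and distinct. Hence
$$\mathfrak u=\mathfrak u_0\oplus\bigoplus_{i\ne j}\mathfrak u_{ij},\qquad\mathfrak u_{ij}\subset\mathrm{Hom}(N_j,N_i),$$
where $\mathfrak u_0$ is the part of weight zero.

Let $y\in\mathfrak u_0$. For generic $s$, property (ii) shows that $\chi(s)\exp(y)$ is annihilated by a separable polynomial. So $y=0$, and $\mathfrak u_0=0$.

Now let $y\in\mathfrak u_{ij}$ and $y'\in\mathfrak u_{jk}$. If $i\ne k$, then $yy'=[y,y']\in\mathfrak u$. If $i=k$, then $[y,y']\in\mathfrak u_0=0$. The products $yy'$ and $y'y$ lie in different diagonal blocks, so both vanish. Thus $\mathfrak u$ is closed under multiplication.

A non-zero product of $n$ homogeneous elements would pass twice through some $N_i$, and so contain a subproduct in $\mathfrak u_0$. Hence $\mathfrak u^n=0$. Each $\mathfrak u^aN/\mathfrak u^{a+1}N$ is a semisimple representation, which $b$ kills by (i). ∎

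For $a\in\mathcal O_E[\mathrm{Gal}_K]$, let $P_a\in\mathbb T[X]$ be its characteristic polynomial under the determinant of §4.1.

**Proposition 4.4.** *The operator $\theta^{2d}P_a(a)^n$ kills $\mathcal S^d(\widehat S)$.*

*Proof.* Take $\mathbb L$ of highest weight $\nu$ as in Lemma 4.3, and write $H^j=H^j(Y_J,W\otimes\mathbb L)$. By the Cayley–Hamilton theorem and Lemma 4.3, $P_a(a)^n$ kills $H^d[1/p]$.

The torsion of $H^d$ is a quotient of $H^{d-1}(Y_J,W\otimes\mathbb L/p^m)$ for large $m$. So by Lemma 4.1, $\theta^d$ kills both this torsion and $H^{d+1}$. The exact sequence
$$0\to H^d/p^m\to H^d(Y_J,W\otimes\mathbb L/p^m)\to H^{d+1}[p^m]\to0$$
shows that $\theta^{2d}P_a(a)^n$ kills the middle term. For fixed $m$ and small $J$, the local system $\mathbb L/p^m$ is constant. We conclude by (4.1). ∎

### 4.4. Proofs of the main results

*Proof of Theorem 1.1(2).* (a) By definition, $\mathbf V(\Pi)$ is a quotient of the image of
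$$\mathcal S^d(\Pi)\widehat\otimes_EC\to\mathcal S^d(\widehat S)\widehat\otimes_EC.$$
On this image $\mathbb T$ acts through the eigensystem of $\rho$, and $\theta$ is invertible by Lemma 4.2. So Proposition 4.4 gives $P_a(a)^n=0$ on $\mathbf V(\Pi)$, where now $P_a(X)=\det(X-r(a))$. This identity is polynomial in the coefficients of $a$, so it holds for all $a\in C[\mathrm{Gal}_K]$.

Let $\mathfrak a$ be the annihilator of the semisimplification of $r\otimes C$. For $a\in\mathfrak a$ we get $a^{n^2}=0$ on $\mathbf V(\Pi)$. A nil ideal kills every simple module. Hence the simple subquotients of $\mathbf V(\Pi)$ are modules over $C[\mathrm{Gal}_K]/\mathfrak a$, that is, constituents of $r\otimes C$.

(b) Choose $\alpha:L\to V$ as in §3.3 with $f\alpha\ne0$, and regard $f\alpha$ as a map to $\widehat S$. By Lemma 4.1 and (4.1), $\theta^d$ kills $\mathcal S^j(\widehat S)$ for $j<d$. By Lemma 4.2 it multiplies $f\alpha$ by a non-zero scalar.

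Proposition 3.4(3) gives $\xi_{f\alpha}\ne0$, and Proposition 3.4(2) shows that this class is non-zero in $\mathbf V(\widehat S)$. It is the image of $\xi_\alpha$ under a map which factors through $\mathbf V(f)$. So $\mathbf V(f)\ne0$. ∎

*Proof of Corollary 1.2.* By symmetry, suppose that the norm from $\widehat\pi(\rho')$ is bounded by a multiple of the norm from $\widehat\pi(\rho)$. Let $\Pi$ be the closure of $\pi$ in $\widehat\pi(\rho)$. The second embedding extends to a morphism $f:\Pi\to\widehat\pi(\rho')$.

By Theorem 1.1(2)(b), the image of $\mathbf V(f)$ is non-zero. By (2)(a), any simple subquotient of this image is a constituent of both $r\otimes C$ and $r'\otimes C$. These have the same dimension and one of them is irreducible. Hence $r\cong r'$. ∎

*Proof of Corollary 1.3.* If $s\cong r$, then by Theorem 1.1(2)(a) the closure of $\pi$ in $\widehat\pi(\rho)$ is one of the completions defining $\widehat\pi_s$. So the embedding extends.

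Conversely, these completions form a directed system, since $\mathbf V$ is additive and preserves injections. A continuous extension to $\widehat\pi_s$ therefore factors through one of them, say through $f:V\to\widehat\pi(\rho)$. This map is non-zero on the image of $\pi$, so $\mathbf V(f)\ne0$. Thus $s\otimes C$ is a constituent of $r\otimes C$, and $s\cong r$ because both have dimension $n$. ∎

## References

[Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.

[Bo] P. Boyer, *Sur la torsion dans la cohomologie des variétés de Shimura de Kottwitz–Harris–Taylor*, J. Inst. Math. Jussieu 18 (2019).

[Br] C. Breuil, *Invariant $\mathcal L$ et série spéciale $p$-adique*, Ann. Sci. ÉNS 37 (2004).

[BD] C. Breuil, Y. Ding, *Hodge filtration and crystalline representations of $\mathrm{GL}_n$*, arXiv:2512.12153.

[BH] C. Breuil, F. Herzig, *Ordinary representations of $G(\mathbb Q_p)$ and fundamental algebraic representations*, Duke Math. J. 164 (2015).

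[BS] C. Breuil, P. Schneider, *First steps towards $p$-adic Langlands functoriality*, J. reine angew. Math. 610 (2007).

[Ch] G. Chenevier, *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, LMS Lecture Note Ser. 414 (2014).

[CDP] P. Colmez, G. Dospinescu, V. Paškūnas, *The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$*, Camb. J. Math. 2 (2014).

[De] P. Deligne, *Travaux de Shimura*, Séminaire Bourbaki, exp. 389 (1971).

[Di] Y. Ding, *$p$-adic Hodge parameters in the crystabelline representations of $\mathrm{GL}_n$*, Publ. Math. IHÉS (2025).

[DR] G. Dospinescu, J. E. Rodríguez Camargo, *A Jacquet–Langlands functor for $p$-adic locally analytic representations*, arXiv:2411.17082.

[GH] B. Gross, M. Hopkins, *Equivariant vector bundles on the Lubin–Tate moduli space*, Contemp. Math. 158 (1994).

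[HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Stud. 151 (2001).

[He1] Y. He, *Toward the $p$-adic Hodge parameters in the potentially crystalline representations of $\mathrm{GL}_n$*, arXiv:2602.21063.

[He2] Y. He, *Towards the $p$-adic Hodge parameters in semistable representations of $\mathrm{GL}_n(\mathbb Q_p)$*, arXiv:2604.01846.

[Ko] R. Kottwitz, *On the $\lambda$-adic representations associated to some simple Shimura varieties*, Invent. Math. 108 (1992).

[LP] K.-W. Lan, L. Pan, *Some vanishing results for the rational completed cohomology of Shimura varieties*, arXiv:2603.27932.

[LSW] Z. Li, B. Su, Z. Wu, *Locally analytic vectors in the completed cohomology of quaternionic Shimura curves*, arXiv:2601.13625.

[Li] K. Liu, *Local-global compatibility of mod $p$ Langlands program for certain Shimura varieties*, arXiv:2106.10674.

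[Mo] A. Molev, *Yangians and classical Lie algebras*, Math. Surveys Monogr. 143 (2007).

[Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ÉNS 51 (2018).

[Pa1] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).

[Pa2] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves II*, arXiv:2209.06366.

[RSZ] M. Rapoport, B. Smithling, W. Zhang, *Arithmetic diagonal cycles on unitary Shimura varieties*, Compos. Math. 156 (2020).

[RZ] M. Rapoport, T. Zink, *Period spaces for $p$-divisible groups*, Ann. of Math. Stud. 141 (1996).

[RC] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.

[Sc] P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. ÉNS 51 (2018).

[SW] P. Scholze, J. Weinstein, *Moduli of $p$-divisible groups*, Camb. J. Math. 1 (2013).

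[Va] Y. Varshavsky, *$p$-adic uniformization of unitary Shimura varieties*, Publ. Math. IHÉS 87 (1998); *II*, J. Differential Geom. 49 (1998).

[We] T. Wedhorn, *Congruence relations on some Shimura varieties*, J. reine angew. Math. 524 (2000).
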